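\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\title[Parity sheaves and $p$-adic classical groups]{Parity sheaves on graded Lie algebras and modular characters of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assume}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\bG}{\mathbf G}
\newcommand{\bi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
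\DeclareMathOperator{\h}{H}
\begin{document}

\begin{abstract}
Let $\bG$ be $Sp_{2n}(F)$ or the split group $SO_{2n+1}(F)$, where $F$ is a $p$-adic field with residue field of odd order $q$. Let $\ell$ be a prime not dividing $2p\prod_{i=1}^n(q^i+1)$. We prove a Kazhdan--Lusztig character formula for all irreducible smooth representations of $\bG$ over $\overline{\mb F}_\ell$. They correspond to parity sheaves on graded classical Lie algebras, and their multiplicities in standard modules are ranks of stalks. There is no restriction on the depth, and $\ell$ need not be banal or large.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\mb Q_p$, with $p$ odd and residue field of order $q$. Let $\bG=\bG_n$ be $Sp_{2n}(F)$ or the split group $SO_{2n+1}(F)$, and let $\hat\bG\subset GL_N$ be its dual group. In characteristic $0$, the Langlands parameters with a given semisimple part form a graded piece $\mf g_1$ of a Lie algebra. The multiplicities of irreducible representations in standard ones are read off from intersection cohomology complexes on $\mf g_1$. This is the $p$-adic Kazhdan--Lusztig conjecture of Zelevinsky and Vogan, proved for $\bG$ in \cite{So} on the basis of Lusztig's work \cite{Lu1,Lu2}.

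Chatterjee \cite{Ch} showed, assuming two conjectures, that the geometric half of this theory survives in positive characteristic if one uses the parity sheaves of \cite{JMW}. In this paper we prove that these sheaves compute the modular characters of $\bG$. We assume neither conjecture.

\begin{assume}\label{ass}
The prime $\ell$ does not divide $2p\prod_{i=1}^n(q^i+1)$.
\end{assume}

For odd $\ell\neq p$, this says that $\ell$ is banal for $\bG$ or that $q$ has odd order modulo $\ell$. Primes of the second kind are called linear. They include all odd divisors of $q-1$.

Let $\Bbbk=\overline{\mb F}_\ell$. To a semisimple parameter $\varphi:W_F\to\hat\bG(\Bbbk)$ we attach, in section \ref{s2}, a complex group $G_0$ acting on the nilpotent cone $\mc N$ of a graded piece $\mf g_1$. The grading can be cyclic when $\ell$ is not banal. Let $\mathscr I(\varphi)$ be the set of pairs $(\mc O,\eta)$, where $\mc O\subset\mc N$ is an orbit and $\eta$ is an irreducible equivariant local system on which $-1\in G_0$ acts trivially.

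We also single out a class of lifts $\varphi'$ of $\varphi$ to characteristic $0$, called $\ell$-regular. A pair in $\mathscr I(\varphi')$ is given by a point $x$ and a character $\eps$ of its component group $A'(x)$, and $x$ is also a point of $\mc N$. Let $Z(\varphi',x,\eps)$ be the Aubert dual of the corresponding standard module. Remark \ref{norm} gives the normalization of $\eps$. Our main results are as follows.

\begin{theorem}\label{main}
Let $\ell$ satisfy assumption \ref{ass}.
\begin{enumerate}
\item The parity sheaf $\mc E(\mc O,\eta)$ with coefficients in $\Bbbk$ exists for every pair.
\item There is a bijection $(\varphi,\mc O,\eta)\mapsto\pi(\varphi,\mc O,\eta)$ from $\coprod_\varphi\mathscr I(\varphi)$ onto the set of irreducible smooth $\Bbbk$-representations of $\bG$.
\item For every $\ell$-regular lift $\varphi'$ of $\varphi$, the reduction modulo $\ell$ of $Z(\varphi',x,\eps)$ is
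\[
\sum_{(\mc O,\eta)\in\mathscr I(\varphi)}\ \sum_j\dim\Hom_{A'(x)}\big(\eps,\h^j(\mc E(\mc O,\eta))_x\big)\cdot\pi(\varphi,\mc O,\eta).
\]
\end{enumerate}
\end{theorem}

For suitable lifts these equations form a unitriangular system, so they determine every irreducible modular character of $\bG$. For $\ell$ larger than a bound depending only on $n$, the stalks are those of intersection cohomology in characteristic $0$ (corollary \ref{cor}). In general they are not, already in type $A$ \cite{Wi}.

For $GL_n$, Vign\'eras \cite{Vi2} described the unipotent block in terms of the affine $q$-Schur algebra, and Miemietz and Stroppel \cite{MS} identified its completions with completed quiver Schur algebras. This is the model for our proof. For finite classical groups, Gruber and Hiss \cite{GH} reduced the decomposition numbers at linear primes to type $A$. Quivers with an involution were used for affine Hecke algebras of type $B$ in \cite{VV}, and their Schur algebras, without cuspidal local systems, appear in \cite{Pr}. Lifting at banal primes is studied in \cite{Dr}. We know of no earlier formula for the irreducible modular characters of $\bG$.

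We do not treat $\ell=2$ or the primes dividing some $q^i+1$ with $i\le n$. At the latter primes even the problem for finite classical groups is open \cite{DN}.

\subsection{Outline}
Section \ref{s2} fixes the notation. Section \ref{s3} studies an algebra of Demazure operators. Sections \ref{s4} and \ref{s5} prove the cleanness and parity statements that we need. Section \ref{s6} realizes the algebra of section \ref{s3} through parity sheaves, and section \ref{s7} realizes it through $\bG$. In section \ref{s8} we compare the two by deforming $q$ to a root of unity. Section \ref{s9} contains examples.

\tableofcontents

\section{Background}\label{s2}
Let $\mb O$ be a discrete valuation ring finite over the Witt vectors of $\Bbbk$, with uniformizer $\varpi$ and fraction field $\mb K$. We enlarge it when necessary. Let $d$ be the order of $q$ in $\Bbbk^\times$. By assumption \ref{ass}, either $d$ is odd or $d>2n+1$. Fix $\sqrt q\in\mb O$, of odd order in $\Bbbk^\times$ if $d$ is odd. All varieties are complex.

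\subsection{Symmetric data}
A \emph{symmetric datum} consists of the following.
\begin{itemize}
\item A finite quiver $Q$ whose components are oriented paths or oriented cycles of odd length. Loops are allowed.
\item An involution $i\mapsto i^*$ of $Q$ which reverses the arrows.
\item A space $V=\bigoplus V_i$ with a nondegenerate form pairing $V_i$ with $V_{i^*}$. The form is symmetric or alternating on each $*$-orbit of components.
\end{itemize}
A component is \emph{stable} if $*$ preserves it. Let $G_0$ be the group of graded isometries. Let $\mf g_1$ be the space of skew-adjoint representations of $Q$ on $V$, and let $\mc N$ be its nilpotent cone.

An element $x\in\mc N$ is a sum of graded Jordan blocks, called \emph{segments}, and these determine its orbit. The reductive part $F_x$ of its stabilizer has a general linear factor for each pair of distinct dual segments, and an orthogonal or symplectic factor for each self-dual segment. Thus $A(x)=\pi_0(F_x)$ is an elementary abelian $2$-group. Since $\ell$ is odd, the equivariant cohomology of every local system on an orbit is even, and \cite{JMW} applies.

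We denote by $h$ the grading of $V$ by position in the segments of $x$, each segment being centred at $0$. It is half of a Jacobson--Morozov cocharacter.

\subsection{Cuspidal data}
A \emph{cuspidal datum} is an orthogonal decomposition $V=V^c\oplus(U\oplus U^*)$, with $U$ and $U^*$ graded and isotropic, together with a pair $(x_c,\eps_c)$ on $V^c$. We take it up to conjugacy and impose the following conditions. The space $V^c$ lives on the stable components. On each of them $x_c$ has self-dual segments of lengths $2a-1,2a-3,\dots$, where $a\in\mb Z_{\geq0}$ for a symmetric form and $a\in\frac12+\mb Z_{\ge0}$ for an alternating form. Finally $\eps_c$ is a cuspidal character of $A(x_c)$ in Lusztig's sense.

\subsection{Representations of the Weil group}\label{weil}
Let $I'$ be the kernel of the map from the inertia group to $\mb Z_\ell(1)$. Let $\psi$ be an irreducible representation of $I'$, and let $W_\psi$ be its stabilizer in $W_F$, of residue degree $f$. It extends to a representation $\tilde\psi$ of $W_\psi$ over $\mb O$ whose determinant on inertia has order prime to $\ell$, and this extension is unique on inertia.

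The irreducible representations of $W_F$ containing $\psi$ are the representations induced from $\tilde\psi\otimes\theta$, with $\theta$ an irreducible representation of $W_\psi/I'\cong\mb Z_\ell\rtimes\mb Z$ \cite[\S2.4.4]{CHT}. If $\theta$ is the unramified character with Frobenius value $X$, we write $\tau_\psi(X)$. Over $\Bbbk$ there are no others. Twisting by the norm character $\nu$ multiplies $X$ by $v^2$, where $v=q^{f/2}$.

A representation over $\mb K$ is \emph{$\ell$-regular} if it is a sum of representations $\tau_\psi(X)$ with $X\in\mb O^\times$. We call the family $\tau_\psi$ a \emph{class}. If it is stable under duality, we normalize it so that $\tau_\psi(X)^\vee=\tau_\psi(X^{-1})$.

\begin{lemma}\label{selfdual}
Every irreducible self-dual representation of $W_F$ of dimension at most $N$, over $\Bbbk$ or $\overline{\mb K}$, is some $\tau_\psi(\pm1)$.
\end{lemma}
\begin{proof}
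Otherwise $\theta$ contains a nontrivial character of $\mb Z_\ell$ which is conjugate under $W_F$ to its inverse. Then $-1$ is a power of $q$ modulo $\ell$, so $d$ is even. The dimension is at least $f\dim\theta\ge d>N$, a contradiction.
\end{proof}

\subsection{The datum of a parameter}\label{datum}
Let $\varphi$ be a semisimple parameter over $\Bbbk$ or $\mb K$. The vertices of $Q$ are its irreducible constituents, the arrows are $\tau\to\tau\nu$, and $*$ is duality. The dimension of $V_\tau$ is the multiplicity of $\tau$.

A stable component contains a self-dual vertex $\tau$, or an arrow $\tau\nu^{-1/2}\to\tau\nu^{1/2}$ with $\tau$ self-dual. The form on it is symmetric if $\tau$ has the same sign as $\hat\bG$, and alternating otherwise. A cycle accounts for dimension at least $d$ in $\varphi$, so cycles occur only for odd $d$. They then have odd length, and by the choice of $\sqrt q$ both descriptions give the same $\tau$.

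If $\varphi'$ is an $\ell$-regular lift of $\varphi$, the datum of $\varphi$ is obtained from that of $\varphi'$ by coarsening the grading. We mark objects attached to $\varphi'$ with a prime. Thus $G_0'\subset G_0$ and $\mc N'\subset\mc N$.

\section{Lemmas on Demazure operators}\label{s3}
Let $W$ be the Weyl group of type $B_r$, with positive roots $e_j\pm e_k$ ($j<k$) and $e_j$. Everything below also applies in the \emph{linear case}, where $W=S_r$ and only the roots $e_j-e_k$ are kept. The letter $J$ denotes a composition of $r$, with Young subgroup $W_J\subset S_r$. We write $J=\emptyset$ when $W_J$ is trivial. Fix $a_+,a_-\in\frac12\mb Z_{\ge0}$ and a regular domain $A$ containing $\frac12$.

\subsection{Two rings}
The \emph{multiplicative ring} is $R=A[X_1^{\pm1},\dots,X_r^{\pm1}]$. Given $v\in A^\times$ with $v^2\ne-1$, put
\[
c_\alpha=\frac{1-v^2X^{-\alpha}}{1-X^{-\alpha}}\quad(\alpha\text{ long}),\qquad
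c_\alpha=\frac{(1-v^{2a_+}X^{-\alpha})(1+v^{2a_-}X^{-\alpha})}{(1-X^{-\alpha})(1+X^{-\alpha})}\quad(\alpha\text{ short}).
\]
For the \emph{additive ring}, take $v$ in $E=\Bbbk$ or $\mb K$ with $v^2\neq-1$, a $W$-orbit $\Omega\subset(E^\times)^r$, and $\hbar\in A$. Put $R=\prod_{\bi\in\Omega}A[x_1,\dots,x_r]$. On the component $\bi$, define $c_\alpha$ by replacing each factor $1\mp v^{2b}X^{-\alpha}$ with $\alpha-b\hbar$ if it vanishes at $\bi$, and with $1$ otherwise.

In both cases put $R^J=R^{W_J}$ and $Z=R^W$. Each $R^J$ is free over $Z$. Let $c_J$ be the product of the $c_\alpha$ over the positive roots of $W_J$. We consider the following operators on $\bigoplus_JR^J$: multiplication by $R^J$, the inclusions $\iota_J:R^J\to R$, and
\[
m_J(g)=\sum_{w\in W_J}w(c_Jg),\qquad D_s(g)=(1+s)(c_{\alpha_s}g)\quad(g\in R,\ s\text{ a simple reflection}).
\]

\begin{definition}
The algebra $\mc S(R)\subset\End_Z(\bigoplus R^J)$ is the reflexive hull over $Z$ of the algebra generated by these operators.
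\end{definition}

\begin{remark}\label{transport}
Multiplying the $c_\alpha$ by units does not change $\mc S(R)$, and reflexive hulls commute with flat base change. So a $W$-equivariant isomorphism between completions of two such rings, matching the $c_\alpha$ up to units, identifies the completed algebras. This is a form of the change of variables of \cite{BK}.
\end{remark}

\begin{lemma}\label{recog}
Let $S\subset\End_Z(\bigoplus R^J)$ be a reflexive subalgebra containing the operators above. If the corner $1_\emptyset S1_\emptyset$ is generated by $R$ and the $D_s$, then $S=\mc S(R)$.
\end{lemma}
\begin{proof}
Let $\mf q$ be a prime of height one of $R$. There is at most one root $\alpha$ of $W_J$ such that $c_\alpha$ vanishes at $\mf q$, because $v^2\neq-1$. So $c_J$ does not vanish at some $W_J$-conjugate of $\mf q$. Inertia groups have order at most $2$, hence $m_J$ is surjective after localization at any prime of height one of $Z$. There we have $1_J=m_Jg\iota_J$ for some $g$, so $S$ is generated by its corner, the $\iota_J$ and the $m_J$.
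\end{proof}

\subsection{The affine Schur algebra}\label{schur}
In the multiplicative case, $R$ and the $T_s=D_s-1$ generate the affine Hecke algebra $H$ with parameters $v^2,v^{2a_\pm}$, in its polynomial representation. Let $Y_J$ be the $H$-module induced from the character $T_s\mapsto v^2$ of the Hecke algebra of $W_J$. Then $\Hom_H(Y_J,R)=R^J$, and the natural maps $H\rightleftarrows Y_J$ induce $\iota_J$ and $m_J$. Homomorphisms between $H$-modules which are free over $Z$ form a reflexive module. Lemma \ref{recog} therefore gives
\begin{equation}\label{eqschur}
\mc S(R)=\End_H\Big(\bigoplus_JY_J\Big)^{\rm op}.
\end{equation}
We denote this algebra by $\mc S_{A,v}$. It has the usual basis indexed by double cosets, so it commutes with all base changes of $(A,v)$.

\subsection{An upper bound}
The next argument follows the residue method of \cite{GKV}. Put $c=\prod_{\alpha>0}c_\alpha$ and $N(w)=\{\alpha>0\mid w^{-1}\alpha<0\}$. Let $D_w$ be the product of the $D_s$ along a reduced word for $w$. Its leading term is $\big(\prod_{N(w)}c_{-\alpha}\big)w$.

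\begin{lemma}\label{upper}
Let $R$ be additive, with $A=\mb O[\hbar]$ a polynomial ring. Suppose that $\phi\in\End_Z(R)$ has an adjoint in $\End_Z(R)$ for the form $\sum_ww(gg'c)$. Then $\phi\in\bigoplus_wRD_w$.
\end{lemma}
\begin{proof}
Write $\phi=\sum\phi_ww$ with rational coefficients. Localize the condition $\phi(R)\subset R$ at a prime of height one. It shows that the $\phi_w$ have poles only along hyperplanes $\alpha=0$ in components fixed by $s_\alpha$. These poles are simple, and $\phi_w+\phi_{s_\alpha w}$ is regular there. Let $w$ be maximal in the Bruhat order with $\phi_w\neq0$. Then $\phi_w$ has poles only along roots in $N(w)$.

The adjoint is $c^{-1}\circ\sum w^{-1}\circ\phi_wc$. By the same argument, $\phi_w\prod_{N(w)}c_\alpha/c_{-\alpha}$ is regular away from the reflection hyperplanes. The zeros of the various $c_\beta$ are distinct hyperplanes whose equations involve $\hbar$. So $\phi_w$ vanishes on the zeros of $c_{-\alpha}$ for $\alpha\in N(w)$.

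The function $c_{-\alpha}$ has a pole along the reflection hyperplane of $\alpha$, except when $\alpha$ is short and the relevant $a_\pm$ is $0$. In that case $c$ is a unit along all translates of the hyperplane, and the condition on the adjoint says that $\phi_w+s_\alpha(\phi_{s_\alpha w})$ is regular. Since $s_\alpha$ changes the sign of a residue, $\phi_w$ is regular there.

Hence $\phi_w\in R\prod_{N(w)}c_{-\alpha}$. The $D_s$ are self-adjoint, so we can subtract a multiple of $D_w$ and use induction.
\end{proof}

\section{Induction and restriction}\label{s4}
Fix a symmetric datum. Sheaves have coefficients in $\mb O$, $\Bbbk$ or $\mb K$.

\subsection{Two kinds of induction}
A real cocharacter $y$ of $G_0$ defines a parabolic subgroup $P_y$ with Levi factor $L_y$. For $t\in\{0,1\}$, put $\mf p=\mc N\cap\mf g_1^{y\geq t}$ and $\mf l=\mc N\cap\mf g_1^{y=t}$. The diagram
\[
\mf l\longleftarrow\mf p\longrightarrow G_0\times^{P_y}\mf p\longrightarrow\mc N
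\]
defines a functor $\Ind^t_y$ by pullback and pushforward, with no shift. Let $\Res^t_y$ be its right adjoint. The case $t=0$ is the parabolic induction of \cite{Lu1,Ch}, and $t=1$ is the spiral induction of \cite{LY}. The pair $(L_y,\mf l)$ comes from a symmetric datum with vertices in $Q\times\mb R$. If $t=1$, that datum has no cycles.

\subsection{Transitivity and the Mackey formula}
For $M\gg0$ we have
\[
\Ind^0_\lambda\Ind^1_y=\Ind^1_{y+M\lambda},\qquad \Ind^1_y\Ind^0_\lambda=\Ind^1_{y+\lambda/M}.
\]
If $Q$ has no cycles, some central $y_0$ has weight $1$ on $\mf g_1$, and $\Ind^1_y=\Ind^0_{y-y_0}$.

\begin{lemma}[cf.\ \cite{LY}]\label{mackey}
The complex $\Res^1_{y'}\Ind^1_y\mc F$ has a finite filtration indexed by $P_{y'}\backslash G_0/P_y$. If a representative is chosen so that $y$ and $y'$ commute, the corresponding piece is an even shift of $\Ind^0_{y-y'}\Res^0_{y'-y}\mc F$.
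\end{lemma}
\begin{proof}
Use base change, and stratify the fibre product of $\mf p/P_y$ and $\mf p'/P_{y'}$ over $\mc N/G_0$ by double cosets. The stratum is $(\mf p\cap\mf p')/(P_y\cap P_{y'})$. It maps to the correspondence defining $\Ind^0_{y-y'}\Res^0_{y'-y}$, and the fibres are quotients of affine spaces by unipotent groups.
\end{proof}

\subsection{Cleanness for cuspidal data}
Let $\mf l^c$ be the space $\mf l$ for the datum $V^c$, with $y=h$ and $t=1$. The orbit of $x_c$ is open in $\mf l^c$. Let $j$ be its inclusion, and put $\mc C=j_!\eps_c$.

\begin{theorem}\label{clean}
We have $j_!\eps_c=j_*\eps_c$ over $\mb O$ and over $\Bbbk$.
\end{theorem}
\begin{proof}
We may assume that $V^c=\bigoplus V_b$ is a single path, indexed by position. The open orbit is the complement of the zeros of the functions $f_b=\det(x^{2b}:V_{-b}\to V_b)$, $b>0$. In particular $j$ is affine.

Choose $n_b\in\mb O$ whose reductions are linearly independent over $\mb F_\ell$. Over $\Lambda=\mb O[[z]]$, tensor $\eps_c$ with the pullbacks under the $f_b$ of the rank one local systems with monodromy $1+n_bz$. Let $\Psi$ be the cone of $j_!\to j_*$ for this local system.

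A point $x$ outside the open orbit has a segment $\Delta\ne\Delta^*$. Scale $\Delta$ and $\Delta^*$ inversely. This cocharacter fixes $x$, and $f_b$ has weight $2k_b$ for it, where the $k_b\in\{0,\pm1\}$ are not all zero. The monodromy along its orbits is $\prod(1+n_bz)^{2k_b}=1+uz$, with $u$ a unit. This monodromy acts trivially on the stalk cohomology at a fixed point, so $z$ kills $\h^*(\Psi_x)$.

By cleanness in characteristic $0$ \cite[\S4]{Lu1} and Nakayama's lemma, $\Psi_x$ vanishes after localization at $(z)$. Thus $\Psi_x$ is a perfect complex over $\Lambda$ with cohomology of finite length.

Now $\Psi\otimes^L\Bbbk$ is the cone of a map of perverse sheaves. If it is nonzero, its stalk at a general point $x$ of its support lies in two consecutive degrees. Then $\Psi_x$ is a nonzero two-term complex of free modules with cohomology of finite length. This is impossible over a regular local ring of dimension $2$. Hence $\Psi=0$, and we put $z=0$.
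\end{proof}

\section{Existence of parity sheaves}\label{s5}
Fix a cuspidal datum. Let $y$ be a real cocharacter which preserves $U$ and $U^*$, equals $h$ on $V^c$, has no weight in $\frac12\mb Z$ on $U$, and satisfies $\mf g_1^{y=1}=\mf l^c$. We call $\Ind^1_y\mc C$ a \emph{Lusztig sheaf}. It is self-dual up to an even shift, by theorem \ref{clean}. By transitivity, both kinds of induction take Lusztig sheaves to Lusztig sheaves.

\begin{theorem}\label{parity}
\begin{enumerate}
\item Every proper parabolic restriction of $\mc C$ is zero.
\item Lusztig sheaves are even. Over $\mb O$ their stalks are free.
\item For every pair $(\mc O,\eta)$, the parity sheaf $\mc E(\mc O,\eta)$ exists. Up to shift it is a summand of a Lusztig sheaf, for a unique cuspidal datum.
\end{enumerate}
\end{theorem}
\begin{proof}
In characteristic $0$ these statements are in \cite[\S\S4, 7, 21]{Lu1}. They pass from special orthogonal to orthogonal groups by induction from the identity component. We argue by induction on $\dim V^c$.

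\emph{Step 1. Part (1) implies that $\Hom^*$ between Lusztig sheaves is even.}
By (1) and its Verdier dual, a piece of the filtration in lemma \ref{mackey} contributes only if the two cuspidal parts coincide. It then contributes an even shift of the cohomology ring of the classifying space of a product of general linear groups. In particular there are no morphisms between Lusztig sheaves for different cuspidal data.

\emph{Step 2. Part (1) implies (2).}
Let $\mc L$ be a Lusztig sheaf over $\Bbbk$. It is enough to show that its costalk at each $x$ is even. Take $y=h+\lambda$, where $\lambda$ is a small generic cocharacter of $F_x$. By $\mf{sl}_2$-theory, $x$ lies in the open orbit of $\mf l$, and $x+\mf g_1^{y>1}$ lies in the orbit of $x$. So the stalk of $\Res^1_y\mc L$ at $x$ is an even shift of the costalk of $\mc L$. By lemma \ref{mackey} and (1), $\Res^1_y\mc L$ is filtered by even shifts of Lusztig sheaves.

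We may therefore replace the datum by that of $\mf l$, and treat one $*$-orbit of components at a time. On a pair of dual components, $x$ is one segment with its dual. Then $G_0$ is a torus, and Lusztig sheaves are constant sheaves on coordinate subspaces.

On a stable component, $x$ is a sum of distinct self-dual segments and has finite stabilizer. Every other orbit has a segment which is not self-dual. For such an orbit the reduction above leads to a smaller stable component. So by induction on $\dim V$ the sheaf $\mc L$ is even off the open orbit.

Let $i$ be the inclusion of the complement of the open orbit. The module $\Hom^*(i^*\mc L,i^!\mc L)$ is filtered by Cohen--Macaulay modules of positive dimension over $\h^*_{G_0}(\mathrm{pt})$, one for each orbit. It therefore has no nonzero finite-dimensional submodule. The endomorphisms of $\mc L$ on the open orbit form a finite-dimensional module, so the connecting map vanishes. By step 1 these endomorphisms are even. (A similar use of extension algebras appears in \cite{Ka2}.)

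It follows that each $A(x)$-isotypic part of $\h^*(\mc L_x)$ lies in degrees of one parity. Torsion over $\mb O$ would produce both parities. So the stalk over $\mb O$ is free, and it is even by the result in characteristic $0$.

\emph{Step 3. Part (2) implies existence in (3).}
Let $x\in\mc O$ and $y=h$. By the result in characteristic $0$ and (2), $\eta$ occurs in the stalk at $x$ of a Lusztig sheaf $\mc L$ on $\mf l$. The map $G_0\times^{P_y}\mf p\to\mc N$ has image $\overline{\mc O}$ and is an isomorphism over $\mc O$. So the even complex $\Ind^1_y\mc L$ has a shift of $\mc E(\mc O,\eta)$ as a summand. Uniqueness of the cuspidal datum follows from step 1.

\emph{Step 4. Proof of (1).}
Let $\lambda$ define a proper parabolic subgroup for the datum of $\mf l^c$. All cuspidal data of the Levi factor have smaller $V^c$. By induction, its Lusztig sheaves $\mc L$ generate its derived category, and the $\Ind^0_\lambda\mc L$ have free stalks. By cleanness, $\Hom^*(\Ind^0_\lambda\mc L,\mc C)$ is computed on the open orbit, so it is free over $\mb O$. It vanishes over $\mb K$, hence it vanishes. Thus $\Res^0_\lambda\mc C=0$.
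\end{proof}

\section{The endomorphism algebra of the monomial sheaves}\label{s6}
The datum of a parameter is a product over classes, taken up to duality. We fix one class, and a cuspidal datum with $r=\dim U>0$. Then $f\le n$, so $v^2\ne-1$. We write the argument for a self-dual class. A pair of dual classes gives the linear case, with $V^c=0$ and $U$ the part of $V$ in one of them.

The vertices are now values of $X$, and the arrows are $i\to v^2i$. Let $a_\pm$ be the numbers that the cuspidal datum attaches to $\tau_\psi(\pm1)$. If the corresponding part of $V^c$ is zero, this number is $0$ or $\frac12$ according to the sign in subsection \ref{datum}. Let $\Omega$ be the $W$-orbit of the sequence of degrees of a homogeneous basis of $U$.

Let $\mc X_J$ be the smooth variety of pairs $(U_\bullet,x)$ satisfying the following conditions. The flag $U_1\subset\dots\subset U_k$ is graded and isotropic, of type $J$, with degrees in $\Omega$. The element $x\in\mf g_1$ satisfies $xU_j\subset U_{j-1}$ and induces a conjugate of $x_c$ on $U_k^\perp/U_k$. Let $\mc L_J$ be the pushforward to $\mc N$ of the local system $\eps_c$ on $\mc X_J$. It is a sum of Lusztig sheaves, for cocharacters with widely separated weights on $U$. We call the $\mc L_J$ \emph{monomial sheaves}, and put $\mc L=\bigoplus_J\mc L_J$.

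Let $\mb C^\times$ act on $\mf g_1$ with weight $-2$, and let $\hbar$ be twice the generator of $\h^2_{\mb C^\times}(\mathrm{pt})$. Put
\[
\tilde{\mc A}=\Hom^*_{G_0\times\mb C^\times}(\mc L,\mc L),\qquad \mc A=\Hom^*_{G_0}(\mc L,\mc L).
\]

\begin{theorem}\label{ext}
With coefficients in $\mb O$, the algebra $\tilde{\mc A}$ is $\mc S(R)$ for the additive ring over $\mb O[\hbar]$. The algebra $\mc A$ is $\mc S(R)$ for the additive ring over $\mb O$ with $\hbar=0$.
\end{theorem}
\begin{proof}
\emph{Step 1. Freeness.}
The Chern classes of the flag give an action of $R^J$ on $\mc L_J$. The Chern classes of the $V_i$ generate $Z$ over $\mb O[\hbar]$, so $Z$ is central. By step 1 in the proof of theorem \ref{parity}, $\Hom^*(\mc L_I,\mc L_J)$ is filtered by the rings $R^{W_J\cap wW_Iw^{-1}}$, with $w\in W_J\backslash W/W_I$. So it is free over $Z$ of rank $\operatorname{rk}R^I\cdot\operatorname{rk}R^J$.

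\emph{Step 2. The polynomial representation.}
Let $x_0=x_c\oplus0$. Let $\mc F$ be the extension by zero of $\eps_c$ from the orbit $\mc O_0$ of $x_0$. Here we take $\eps_c$ trivial on any new component group of a factor $O(2m)$ of $F_{x_0}$. Then $\End^*(\mc F)=Z$. On $\mc X_J$ the graded ranks of the powers of $x$ are at least those of $x_c$, so $\mc L$ vanishes on $\overline{\mc O}_0-\mc O_0$.

The fibre $Y$ of $\mc X_J$ over $x_0$ consists of the flags with $U_k\subset\ker x_0$ and $U_k\cap\operatorname{im}x_0=0$. It is an affine bundle over a partial flag variety of $F_{x_0}$. The Thom isomorphism and Verdier duality give
\[
\Hom^*(\mc F,\mc L_J)\cong R^J\cong\Hom^*(\mc L_J,\mc F).
\]
We compute the composition pairing by localization on a transverse slice at $x_0$. The fixed points of a maximal torus are indexed by cosets in $W$. Each contributes the Euler class of the normal space of $Y$ divided by that of its tangent space.

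Let $\mf n$ be the nilradical of the flag. The normal space is the cokernel of $\operatorname{ad}x_0:\mf n_0\to\mf n_1$, and the tangent space is the kernel of $\operatorname{ad}x_0$ on $\mf n_0^-$. On the long roots $\operatorname{ad}x_0$ is zero, and the contribution is $c_\alpha$.

For a short root $e_j$, fix a sign and put $a=a_\pm$. Let $\langle b\rangle$ be $x_j-b\hbar$ if $i_j=\pm v^{2b}$, and $1$ otherwise. The segments of $x_c$ end at the positions $b=a-1,a-2,\ldots\geq0$, and they contribute $\prod_b\langle b+1\rangle/\langle b\rangle$. For an alternating form, the weight $2e_j$ contributes a further $\langle\frac12\rangle/\langle0\rangle$. In both cases the product is $\langle a\rangle/\langle0\rangle$. Thus, up to units, the pairing is
\begin{equation}\label{pair}
(g,g')\longmapsto\sum_{w\in W/W_J}w(gg'c/c_J).
\end{equation}
This pairing is perfect over $Z_{(\varpi)}$. So the morphisms factoring through $\mc F$ give all endomorphisms of $\bigoplus R^J$ over that ring. By the ranks in step 1, $\tilde{\mc A}$ acts faithfully on $\bigoplus R^J$.

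\emph{Step 3. The corner.}
By \eqref{pair} and lemma \ref{upper}, $\End^*(\mc L_\emptyset)\subset\bigoplus RD_w$. Shift the summands of $\mc L_\emptyset$ so that they are self-dual. The Mackey piece for $w$ is generated by the fundamental class of its stratum, in degree
\[
\sum_{\alpha\in\pm N(w)}(\dim\mf g_{\alpha,1}-\dim\mf g_{\alpha,0})=\tfrac12\sum_{\alpha\in N(w)}\deg(c_\alpha c_{-\alpha}).
\]
Here $\mf g_\alpha$ includes the weight $2\alpha$, and linear forms have degree $2$. By \eqref{pair}, the generator of the component $\bi$ of $R$ has degree $\frac12\deg c|_\bi$, up to a common shift. Hence $D_w$ has the degree just displayed.

So our inclusion is a map between graded free $Z$-modules of the same graded rank. Its determinant lies in $\mb O$. It is a unit, since the inclusion is an equality over $Z_{(\varpi)}$. Therefore $\End^*(\mc L_\emptyset)=\bigoplus RD_w$.

\emph{Step 4. Conclusion.}
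On each general linear block of $J$ there are adjunction maps, in both directions, between the skyscraper sheaf at $0$ and the sheaf defined by complete flags. They induce maps $\mc L_J\rightleftarrows\mc L_\emptyset$. On $\bigoplus R^J$ these act as they do on costalks at $0$, that is, as $\iota_J$ and $m_J$ up to units. Lemma \ref{recog} now gives the first statement.

By freeness $\mc A=\tilde{\mc A}/\hbar$. It acts faithfully by the argument of step 2, and lemma \ref{recog} applies again.
\end{proof}

\section{The blocks of $\bG$}\label{s7}
\subsection{Cuspidal representations}
\begin{lemma}\label{proj}
For $m\le n$, every irreducible cuspidal $\Bbbk$-representation $\sigma$ of $\bG_m$ is projective and lifts to a projective $\sigma_{\mb O}$. This gives a bijection with the supercuspidal representations in characteristic $0$.
\end{lemma}
\begin{proof}
Let $D\ne1$ be a finite $\ell$-subgroup of $\bG_m$. Then $d$ is odd. The character field of a nontrivial irreducible character of $D$ contains $\mu_\ell$, and $-1$ is not a power of $q$ modulo $\ell$. So no nontrivial simple $F[D]$-module is self-dual. Choose one module from each dual pair, and take the sum of their isotypic parts in the natural representation. This isotropic subspace defines a proper parabolic subgroup containing $D$, whose unipotent radical $\mathbf U$ satisfies $\mathbf U^D=1$.

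Let $K$ be a $D$-stable open pro-$p$ subgroup, with idempotent $e_K$. By cuspidality, a large $D$-stable compact subgroup $\mathbf U_0\subset\mathbf U$ satisfies
\[
\sum_{u\in\mathbf U_0/\mathbf U_0\cap K}e_Ku=0\quad\text{on }\sigma^K.
\]
The only coset fixed by $D$ is the trivial one. So the identity of $\sigma^K$ is a sum of relative traces from proper subgroups of $D$. By Higman's criterion and induction on $|D|$, $\sigma^K$ is projective over every finite $\ell$-subgroup normalizing $K$.

By \cite{KS}, $\sigma$ is compactly induced from an irreducible representation $\lambda$ of a compact open subgroup. As $\lambda$ is a summand of some $\sigma^K$, it is projective. Let $\sigma_{\mb O}$ be induced from its projective lift. It is admissible, with endomorphism ring $\mb O$, so $\sigma_{\mb K}$ is irreducible and supercuspidal.

Conversely, the reduction of a supercuspidal representation has a cuspidal constituent $\sigma$. The representation then receives a nonzero map from $\sigma_{\mb K}$, so it equals $\sigma_{\mb K}$.
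\end{proof}

\subsection{Known results}
Let $\mf s$ consist of such a $\sigma$ and of a multiplicity $r_\psi$ for each class up to duality, with $m+\sum r_\psi\dim\tau_\psi=n$. It defines a Bernstein block of $\bG$ in characteristic $0$. We use the following results.
\begin{enumerate}
\item[(a)] Supercuspidal representations of $\bG_m$ correspond to parameters $\bigoplus_\tau\tau\otimes(S_{2a_\tau-1}\oplus S_{2a_\tau-3}\oplus\cdots)$, with $\tau$ self-dual and with a cuspidal character trivial on $-1$. Here $S_k$ is the irreducible representation of $SL_2$ of dimension $k$. This is due to Arthur and M\oe glin; see \cite{AMS}.
\item[(b)] The block $\mf s$ is equivalent, compatibly with parabolic induction, to modules over the tensor product of the algebras $H$ of subsection \ref{schur}. Their ranks are $r_\psi$, and their parameters are $v=q^{f/2}$ and $a_\pm=a_{\tau_\psi(\pm1)}$ \cite{Hei,AMS}.
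\item[(c)] For general linear groups, a component of the Gelfand--Graev representation corresponds to the module induced from the sign character \cite{CS,BS}.
\item[(d)] Second adjointness holds over $\mb O$, so parabolic induction preserves finitely generated projectives \cite{DHKM}. Over $\Bbbk$, the induction of a generic unramified twist of an irreducible representation is irreducible \cite{Da}.
\item[(e)] The block components $\Gamma$ of the Gelfand--Graev representation of $GL_k(F)$ over $\mb O$ are finitely generated and projective. The ring $\End(\Gamma)$ is the centre of the block \cite{Hel}, and this is the ring of invariant functions on the corresponding space of Weil group representations \cite{HM}. Jacquet modules of Gelfand--Graev representations are Gelfand--Graev representations \cite{BH}.
\item[(f)] Cuspidal $\Bbbk$-representations of $GL_k(F)$ are generic, and their supercuspidal support lies in one class. Generic irreducible $\Bbbk$-representations are classified by semisimple representations of $W_F$ \cite{Vi1}.
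\end{enumerate}

We compose the equivalence (b) with the automorphism of $H$ which exchanges the trivial and sign characters and acts on $R$ by the longest element of $W$. On Grothendieck groups this automorphism is Aubert duality \cite{Ka1}. After this twist, the modules in (c) become the $Y_J$.

\subsection{The Schur algebra of a block}
Let $\mc S_{\mf s}$ be the tensor product of the algebras $\mc S_{\mb O,v}$ over the classes. Over $\mb K$ it is Morita equivalent to the tensor product of the $H$.

\begin{theorem}\label{block}
The irreducible $\Bbbk$-representations of $\bG$ are in bijection with the simple modules of the algebras $\mc S_{\mf s}\otimes\Bbbk$, as $\mf s$ varies. For representations in the block $\mf s$, reduction modulo $\ell$ corresponds to reduction of $\mc S_{\mf s}$-modules.
\end{theorem}
\begin{proof}
Let $\Gamma_{\psi,b}$ be the Gelfand--Graev component for the block of the parameters $\tau_\psi(X_1)\oplus\dots\oplus\tau_\psi(X_b)$. Let $M_{\psi,b}$ be its image in the characteristic $0$ block of these parameters. We claim that
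\begin{equation}\label{endM}
\Hom(\Gamma_{\psi,b},M_{\psi,b})=\End(M_{\psi,b})=\mb O[X_1^{\pm1},\dots,X_b^{\pm1}]^{S_b}.
\end{equation}
By projectivity, the first two terms are the image of $\End(\Gamma_{\psi,b})$, which lies in the third by (e). Since $I'$ has pro-order prime to $\ell$, some element of $\mb O[W_F]$ has the single nonzero eigenvalue $X$ on $\tau_\psi(X)$, and another has $X^{-1}$. The coefficients of their characteristic polynomials are invariant functions which generate the third term. This proves \eqref{endM}.

For each ordered sequence $\mu=((\psi_1,b_1),\dots,(\psi_k,b_k))$ compatible with $\mf s$, form the parabolically induced representations
\[
P_\mu=\Gamma_{\psi_1,b_1}\times\dots\times\Gamma_{\psi_k,b_k}\rtimes\sigma_{\mb O},\qquad
M_\mu=M_{\psi_1,b_1}\times\dots\times M_{\psi_k,b_k}\rtimes\sigma_{\mb O}.
\]
Let $P$ and $M$ be their sums over $\mu$. Then $P$ is finitely generated and projective, and $M$ is its image in the block $\mf s$. So $\mc B=\End(M)$ equals $\Hom(P,M)$ and is a quotient of $\End(P)$.

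\emph{Step 1. $\mc B$ is free over $Z$.}
Use second adjointness and the geometric lemma. By cuspidality of $\sigma$, (e) and \eqref{endM}, the module $\Hom(P_\mu,M_{\mu'})$ is filtered by rings of the form $R^J$.

\emph{Step 2. $\mc B_{(\varpi)}$ is a maximal order.}
Extend scalars to the strict henselization of $Z_{(\varpi)}$. The rings $R^J$ split, so $M$ becomes a sum of finitely generated lattices in one irreducible representation. That representation is induced from a generic twist of a cuspidal one, and its reduction is irreducible by (d). So all these lattices are homothetic, and $\mc B$ becomes a matrix algebra.

\emph{Step 3. $\mc B^{\rm op}$ is Morita equivalent to $\mc S_{\mf s}$.}
By (b) and (c), each $M_\mu\otimes\mb K$ corresponds to some $Y_J\otimes\mb K$, compatibly with the action of $R^J$, and every $J$ occurs. Let $\mc B_1$ be the endomorphism algebra of the corresponding sum of modules $Y_J$ over $\mb O$. Then $\mc B$ and $\mc B_1$ are reflexive, and they agree after inverting $\varpi$.

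Both are maximal at $(\varpi)$; for $\mc B_1$ this holds because the $c_\alpha$ are units there. So each is the endomorphism ring of a lattice in $\bigoplus_\mu\operatorname{Frac}(R^J)$ which is stable under $\bigoplus_\mu R^J_{(\varpi)}$. Each $R^J_{(\varpi)}$ is a discrete valuation ring with uniformizer $\varpi$. Hence the two lattices agree after rescaling our identifications by powers of $\varpi$. Then $\mc B=\mc B_1$, and \eqref{eqschur} applies.

\emph{Step 4. Simple modules.}
The exact functor $\Hom(P,-)$ gives a bijection between the simple $\mc B\otimes\Bbbk$-modules and those irreducible $\Bbbk$-representations which are both quotients of $P$ and subquotients of $M$.

Let $\pi$ be any irreducible $\Bbbk$-representation. It is a quotient of some $\rho_1\times\dots\times\rho_k\rtimes\sigma$ with cuspidal factors. By (f) and \eqref{endM}, each $\rho_j$ is a quotient of some $\Gamma_{\psi,b}$ and a subquotient of $M_{\psi,b}$. So $\pi$ arises for some $\mf s$.

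Finally, the projective $P$ for $\mf s$ has no nonzero map to a representation in another block $\mf s'$, as one sees from the cuspidal supports over $\mb K$. So $\mf s$ is unique, and all constituents of the reduction of a representation in the block $\mf s$ belong to $\mf s$. The last assertion follows from exactness.
\end{proof}

\section{The character formula}\label{s8}
Until subsection \ref{end} we work with one class and one cuspidal datum, as in section \ref{s6}. We write $[\xi]$ for the Teichm\"uller representative of the residue of $\xi$.

\subsection{Standard modules}
Let $\Omega'\subset(\mb O^\times)^r$ be an orbit lifting $\Omega$. It defines a datum without cycles, with monomial sheaf $\mc L'$ and algebra $\mc A'$. At $\xi\in\Omega'$ use the formal coordinates $x_j=\log(X_j/\xi_j)$. By remark \ref{transport} and theorem \ref{ext}, they identify the completion of $\mc S_{\mb K,v}$ at $\Omega'$ with the completion of $\mc A'_{\mb K}$. We obtain $\mc S_{\mb K,v}$-modules
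\[
\mc M(x,\eps)=\Hom_{A'(x)}\big(\eps,\h^*(\mc L'_x)\big).
\]
For given $(x,\eps)$, this is nonzero for exactly one cuspidal datum. Indeed, even complexes whose stalks share a character have nonzero $\Hom^*$. We let $Z(\varphi',x,\eps)$ be the class of the corresponding representation of $\bG$, taking tensor products over the classes.

\begin{remark}\label{norm}
By \cite{Lu2,So}, the completion of $H$ at $\Omega'$ is identified with that of $\End^*(\mc L'_\emptyset)$ so that stalks have the classes of Langlands standard modules. That identification and ours agree on $R$. They therefore differ by an automorphism $w\mapsto u_ww$, where $u$ is a cocycle with values in the units of the completed ring.

By Shapiro's lemma, $u$ is cohomologous to a character of the stabilizer of $\xi$ in $W$. This character is trivial on $s_\alpha$ whenever $c_\alpha$ has a pole. So it can be nontrivial only when some $a_\pm$ is $0$, and it then corresponds to tensoring with the determinant of a factor $O(2m)$ of $G_0'$.

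In view of the twist in section \ref{s7}, $Z(\varphi',x,\eps)$ is thus the Aubert dual of the standard module with parameter $(\varphi',x)$. Our $\eps$ is the enhancement used in \cite{AMS,So}, up to a twist by such determinants which does not depend on $x$.
\end{remark}

\subsection{Reduction modulo $\ell$}
The logarithm is not integral. However, when $v$ is replaced by $[v]$, the coordinates
\begin{equation}\label{cayley}
x_j=2\,\frac{X_j-[i_j]}{X_j+[i_j]}\qquad(\bi\in\Omega)
\end{equation}
are $W$-equivariant and match the $c_\alpha$ up to units over $\mb O$. They identify the completion of $\mc S_{\mb O,[v]}$ at $\Omega$ with that of $\mc A_{\mb O}$. The algebras $\mc S_{\mb O,[v]}$ and $\mc S_{\mb O,v}$ have the same reduction.

Hence the simple $\mc S_{\Bbbk,v}$-modules with central character $\Omega$ correspond to the indecomposable summands $\mc E$ of $\mc L_\Bbbk$, up to shift. We denote them by $L(\mc E)$.

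\begin{theorem}\label{mult}
The multiplicity of $L(\mc E)$ in the reduction of $\mc M(x,\eps)$ is
\[
\dim\Hom_{A'(x)}(\eps,\h^*(\mc E_x)).
\]
\end{theorem}
\begin{proof}
\emph{Step 1. A family of modules.}
Write each $\xi_j^{\pm1}$ as $uv^m$, where $u$ depends only on its $v^{2\mb Z}$-orbit. Choose $u=\pm1$ for orbits stable under inversion, and inverse values of $u$ for inverse orbits. Let $B=\mb O[[t,t_u]]$, with one variable $t_u$ for each pair $u\neq u^{-1}$. Replace $v$ by $\mathbf v=[v](1+t)$ and each such $u$ by $[u](1+t_u)$. This deforms $\xi$ to a point $\boldsymbol\xi$ over $B$. The original data are recovered at an $\mb O$-point $b_0$ of $B$.

By construction, an equality between coordinates of $W\xi$, or the vanishing at $W\xi$ of a factor of some $c_\alpha$, holds at $b_0$ if and only if it holds identically. Let $B'$ be obtained from $B$ by inverting $\varpi$ and all such differences and factors which are nonzero. The coordinates $\log(X_j/\boldsymbol\xi_j)$ make $\mathbf M=\mc M(x,\eps)\otimes_{\mb K}B'$ a module over $\mc S_{B',\mathbf v}$, with fibre $\mc M(x,\eps)$ at $b_0$.

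The centre of $\mc S_{B,\mathbf v}$ acts on $\mathbf M$ through a finite local $B$-algebra. So the action extends to the completion $\hat{\mc S}_B$ at $\Omega$.

Let $e_0\in\mc A_{\mb O}$ be an idempotent of degree $0$ whose reduction cuts out $\mc E$. View it in $\hat{\mc S}_B/(t,t_u)$ through \eqref{cayley}, and lift it to an idempotent $e\in\hat{\mc S}_B$. The multiplicity we want is the rank of $e$ on the fibre at $b_0$. Since $B'$ is a domain, it is also the rank of $e$ on $\mathbf M\otimes\mb F$, where $\mb F$ is the fraction field of $\mb K[[t,t_u]]$.

\emph{Step 2. The generic fibre.}
Over $\mb K[[t]]$, put $\hbar=2\log(1+t)$ and $x_j=\log(X_j/[i_j])$. These coordinates identify the completion of $\mc S_{\mb K[[t]],\mathbf v}$ at $[\Omega]$ with that of $\tilde{\mc A}_{\mb K}$.

The exponents of $1+t$ and the $1+t_u$ in the deformed vertices define a torus $D\subset G_0\times\mb C^\times$. Its centralizer in $G_0$ is $G'_0$, and its fixed locus in $\mc N$ is $\mc N'$. The completion of $\h^*_D(\mathrm{pt})$ is $\mb K[[t,t_u]]$. We claim that
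\begin{equation}\label{generic}
\mathbf M\otimes\mb F\cong\Hom_{A'(x)}\big(\eps,\h^*_D(\mc L_x)\big)\otimes\mb F
\end{equation}
as $\tilde{\mc A}$-modules.

Since $F_{x_c}$ is finite, the $D$-fixed locus of $\mc X_J$ is $\mc X'_J$. By the localization theorem, the restriction map $\mc L|_{\mc N'}\to\mc L'$ becomes invertible over $\mb F$. This gives a homomorphism $\tilde{\mc A}\to\mc A'\otimes\mb F$ which is compatible with all equivariant stalks. It translates $x_j$ by $\log(\boldsymbol\xi_j/[i_j])$.

The equivariant stalks at $x_0$ generically give the two polynomial representations. Their Thom classes differ by the Euler class of normal directions with nonzero $D$-weights, which is a unit in the completion. So our homomorphism is the one given by the change of coordinates, up to conjugation by a unit. This proves \eqref{generic}.

\emph{Step 3. The special fibre.}
By evenness, $\h^*_D(\mc L_x)$ is free over $\h_D^*(\mathrm{pt})$. So the rank of $e$ on \eqref{generic} can be computed at $t=t_u=0$, on $\Hom_{A'(x)}(\eps,\h^*(\mc L_x))$. There $e$ becomes the idempotent $e_1$ obtained from $e_0$ by changing from \eqref{cayley} to logarithmic coordinates.

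This change is tangent to the identity, so $e_1-e_0$ has only terms of positive degree. Then $e_1e_0+(1-e_1)(1-e_0)$ is invertible and conjugates $e_0$ to $e_1$. Finally, the stalks of $\mc L$ are free over $\mb O$, so the rank of $e_0$ is the stated dimension.
\end{proof}

If the cuspidal datum does not lift to a given $\varphi'$, then $D$ has no fixed points on $\mc X_J$. In that case the same localization argument gives $\mc L_x=0$ for all $x\in\mc N'$.

\subsection{Every parity sheaf occurs}
Every $x\in\mc N$ has an $\ell$-regular lift with $F'_x=F_x$. To construct it, centre the self-dual segments at $X=\pm1$, and lift each pair of distinct dual segments generically. We call this an \emph{adapted} lift.

\begin{proposition}\label{all}
Every parity sheaf is, up to shift, a summand of a monomial sheaf.
\end{proposition}
\begin{proof}
We treat one $*$-orbit of components at a time. For a pair of dual components, $A(x)$ is trivial and the flag of kernels of the powers of $x$ resolves the orbit closure. For a stable path, every Lusztig sheaf is parabolically induced from $\mc C$, hence is a summand of a monomial sheaf.

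So let $Q$ be a stable cycle. Then $v$ has odd order in $\Bbbk^\times$. Attach to a complex the function sending $(x,a)$, with $a\in A(x)$, to the alternating trace of $a$ on its stalk. The parity sheaves give a basis of the space of such functions. It is enough to show that the span $\mc K$ of the functions of the summands of monomial sheaves is the whole space. By induction on $\dim V$, it contains the function of every complex induced from a proper Levi subgroup.

Call $(x,a)$ \emph{elliptic} if $F_x$ is a product of groups $O(1)$ and $O(2)$, and $a$ is nontrivial in each $O(2)$. If $(x,a)$ is not elliptic, choose a factor of $F_x$ where the condition fails, and let $\lambda$ be the cocharacter defined by an isotropic line in it. Apply $\Ind^0_\lambda$ to local systems on the $L_\lambda$-orbit of $x$, extended by zero. The resulting functions are supported on orbits whose closures contain $x$.

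Their values at $x$ are as follows. If the factor is $O(2)$, we get all functions supported on the elements trivial in that factor. Otherwise we get all functions, multiplied by the trace on the cohomology of a projective space or of a quadric of positive dimension. That trace never vanishes. So $\mc K$ contains the delta function at $(x,a)$, modulo functions supported on larger orbits.

Now let $(x,a)$ be elliptic, and fix adapted lifts of all orbits. For each cuspidal datum, define a linear form on the Grothendieck group of $H_{\overline{\mb K}}$. It takes the value $\eps(a)$ on $\mc M(x,\eps)$ for the chosen lift of $x$, and $0$ on all other standard modules. It vanishes on properly induced modules. Indeed, induction of standard modules corresponds to induction of characters of component groups \cite{So}, and $a$ does not come from a proper Levi subgroup.

The Euler--Poincar\'e pairing is nondegenerate modulo induced modules \cite{OS2}. It is an alternating sum of multiplicities over the finite parabolic subalgebras $H_I$ of $H$, viewed as a Hecke algebra of type $\tilde C_r$ \cite{OS1}. So our linear form is a combination of the forms $\dim\Hom_{H_I}(Y,-)$.

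Each $H_I$ is a tensor product of Hecke algebras of types $A$ and $B$, and every $1+v^m$ is a unit in $\mb O$. Under this condition, \cite{DJ} gives idempotents in the algebra of type $B_s$ which commute with the algebras of $S_k\times S_{s-k}$ and define a Morita equivalence with their sum. Hence the Grothendieck group of $H_I\otimes\mb K$ is spanned by summands, defined over $\mb O$, of modules induced from trivial characters of Young subgroups. Inducing them to $H$ gives summands of the $Y_J$.

Thus our linear form is a combination of ranks of idempotents of $\mc S_{\mb O,v}$. Evaluate it on the adapted lifts, apply theorem \ref{mult}, and sum over cuspidal data. We find that $\mc K$ contains the delta function at $(x,a)$. Descending induction on orbits completes the proof.
\end{proof}

\subsection{Proof of theorem \ref{main}}\label{end}
Part (1) is theorem \ref{parity}.

By lemmas \ref{selfdual} and \ref{proj} and result (a) of section \ref{s7}, a block $\mf s$ together with a central character of $\mc S_{\mf s}\otimes\Bbbk$ is the same as a parameter $\varphi$ together with a cuspidal datum satisfying $\eps_c(-1)=1$. The element $-1$ acts on the monomial sheaves by $\eps_c(-1)$. By theorem \ref{parity} and proposition \ref{all}, each $\mc E(\mc O,\eta)$ with $(\mc O,\eta)\in\mathscr I(\varphi)$ is a summand of a monomial sheaf for exactly one such datum.

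Sheaves and modules factor over the classes. Let $\pi(\varphi,\mc O,\eta)$ be the representation which theorem \ref{block} attaches to $L(\mc E(\mc O,\eta))$. This proves (2). Part (3) follows from theorems \ref{block} and \ref{mult}, both sides being zero when the cuspidal data differ. \qed

\begin{corollary}\label{cor}
The stalks of the parity sheaves express every irreducible $\Bbbk$-representation of $\bG$ as an integral combination of reductions of the $Z(\varphi',x,\eps)$. There is a bound $\ell_0(n)$, independent of $F$, such that for $\ell>\ell_0(n)$ satisfying assumption \ref{ass} these stalks are those of intersection cohomology complexes in characteristic $0$.
\end{corollary}
\begin{proof}
For adapted lifts, the matrix in theorem \ref{main}(3) is square and unitriangular for the closure order. For the second statement, there are finitely many symmetric data with $\dim V\le N$, and finitely many monomial sheaves on each. Their decompositions over $\mb Q$ are defined after inverting finitely many primes, and remain decompositions into indecomposables at almost all primes; see \cite[\S2.5]{JMW}.
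\end{proof}

\section{Examples}\label{s9}
\begin{example}\textbf{$\mf{sp}_4$-case.}
Let $\bG=SO_5(F)$, let $\ell$ be an odd divisor of $q-1$, and let $\varphi$ be trivial. Then $Q$ is a loop, and $\mc N$ is the nilpotent cone of $\mf{sp}_4$. The five parity sheaves are the summands of the Springer sheaf, and their stalks are given by Green functions. The table lists the multiplicities, with one row for each adapted standard module. The sign $-$ marks the nontrivial local system.
\[
\begin{array}{|c|ccccc|}
\hline
&[4]&[2^2]&[2^2]^-&[2,1^2]&[1^4]\\ \hline
{[4]}&1&0&0&0&0\\
{[2^2]}&1&1&0&0&0\\
{[2^2]^-}&0&0&1&0&0\\
{[2,1^2]}&1&1&0&1&0\\
{[1^4]}&1&2&1&1&1\\ \hline
\end{array}
\]
\end{example}

\begin{example}\textbf{A cyclic grading.}
Let $\bG=SO_7(F)$ and $d=3$. Let $\chi$ be a character whose class is not self-dual, and let $\varphi$ be the sum of $\chi\oplus\chi\nu\oplus\chi\nu^2$ and its dual. Then $\mc N=\{z_1z_2z_3=0\}\subset\mb C^3$. The parity sheaves are the constant sheaves on the seven proper coordinate subspaces. So the principal series has seven constituents, each with multiplicity one.

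Complete flags give only lines and planes. Hence the constituent attached to the origin has zero Jacquet module for the Borel subgroup. It is invisible to the Hecke algebra, and this is why the sheaves $\mc L_J$ with $J\ne\emptyset$ are needed.
\end{example}

\begin{example}\textbf{An excluded prime.}
Let $\bG=Sp_4(F)$, and let $\ell$ be an odd divisor of $q+1$. The cuspidal unipotent representation of $Sp_4(\mb F_q)$ has degree $q(q-1)^2/2$, which is prime to $\ell$. So its reduction is not projective, and lemma \ref{proj} fails for the representations compactly induced from it.
\end{example}

\end{document}
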